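\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}
\title{Transcendental entropy of non-Archimedean polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the set of values taken by the topological entropy of polynomials over a non-Archimedean field.

Let $K$ be an algebraically closed field which is complete for a nontrivial valuation $v\colon K\to\RR\cup\{\infty\}$. A rational function $f\in K(z)$ of degree $d\geq 2$ acts continuously on the Berkovich projective line over $K$, which is a compact Hausdorff space. Let $h(f)$ be the topological entropy of this action. On the Riemann sphere the corresponding number is always $\log d$ (see \cite{Lyubich}), but over $K$ it can be smaller. Which numbers occur as $h(f)$? Is $\exp h(f)$ always algebraic?

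The study of $h(f)$ was begun by Favre and Rivera-Letelier in \cite{FRL1}. They proved that $0\leq h(f)\leq\log d$, that $h(f)=0$ exactly when $f$ has potentially good reduction, and that both inequalities can be strict. An example in which $\exp h(f)$ is an irrational algebraic integer was computed in \cite{BBC}. Favre, Truong and Xie \cite{FTX} extended the theory to higher dimensions.

The algebraicity problem has a tame case and a wild case. Every map is tame when the residue characteristic of $K$ is zero or larger than $d$. Favre and Rivera-Letelier showed in \cite{FRL2} that if $f$ is tame, then $\exp h(f)$ is a weak Perron number, and in particular an algebraic integer.

To our knowledge the wild case has remained open, with no transcendental value known over any field. We show that algebraicity fails over every $K$ of positive residue characteristic. In section \ref{realsection} we find all entropies of polynomials when the value group is $\RR$.

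\begin{Theorem}\label{real}
Suppose that $K$ has positive residue characteristic and that $v(K^\times)=\RR$. Then
$$\{h(f)\mid f\in K[z],\ \deg f\geq 2\}=\{0\}\cup[\log 2,\infty).$$
\end{Theorem}

The parameter in the proof of Theorem \ref{real} is the valuation of a coefficient, so that proof gives only countably many entropies over $\mathbb{C}_p$. In section \ref{mainsection} we give a second construction, which needs no hypothesis on the value group.

\begin{Theorem}\label{main}
For each prime $p$ there is a constant $\lambda_p$ with the following property. If $K$ has residue characteristic $p$ and $\lambda\geq\lambda_p$ is a real number, then $h(f)=\log\lambda$ for some polynomial $f\in K[z]$. The coefficients of $f$ can be taken in a finite extension of $\mathbb{Q}_p$ or of $\mathbb{F}_p((T))$, according to the characteristic of $K$.
\end{Theorem}

\begin{Corollary}\label{transcendental}
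Over every $K$ of positive residue characteristic, and in particular over $\mathbb{C}_p$ for every prime $p$, there is a polynomial $f$ for which $\exp h(f)$ is transcendental.
\end{Corollary}

Our constructions leave two points undecided.

\begin{Question}
Is every real number $\geq\log 2$ the entropy of a polynomial over $\mathbb{C}_p$?
\end{Question}

\begin{Question}
Can $\exp h(f)$ be transcendental when the coefficients of $f\in\mathbb{C}_p[z]$ are algebraic over $\mathbb{Q}$?
\end{Question}

We close the introduction with an account of the method. The guiding idea comes from Sanyal's work \cite{Sanyal} on valuations dominating $k[[x,y]]$. There a valuation is built from an infinite sequence of polynomials, each obtained by squaring the previous one and correcting the result. Their values satisfy $r_{i+1}=2r_i+1+e_{i+1}$, with a free digit $e_{i+1}$ at every stage. When the digits are read from the expansion of a real number, the associated counting function has a prescribed rate of growth.

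Points of the Berkovich Julia set of a polynomial $f$ are semivaluations on $K[z]$, and the iterates of $f$ supply the infinite sequence of polynomials. The counting function is the number $\alpha(n)$ of disks in the $n$th preimage of the unit disk, and its growth rate is $h(f)$. In section \ref{realsection}, the radii of these disks obey a recursion with one free digit at each stage, and wild ramification makes a disk split under pullback precisely when its radius is below a threshold. We place the threshold at the radius given by the digits of $(\lambda-2)/(Q-1)$, where $Q$ is a power of $p$. In section \ref{mainsection} the digits are stored in the itineraries of critical values.

Several other ingredients are borrowed. Nested preimages of a disk are a standard tool (see \cite{Kiwi}). Benedetto \cite{Ben1} chose parameters of wild polynomials so as to prescribe an itinerary. Our piecewise linear expansion is in the spirit of Parry \cite{Parry} and Milnor and Thurston \cite{MT}, and the greedy choice of digits in section \ref{mainsection} goes back to R\'enyi \cite{Renyi}.

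\section{Notation}

From now on $K$ has residue characteristic $p>0$. We write $\OO$ for its valuation ring and $\mm$ for the maximal ideal. Multiplying $v$ by a positive constant does not change $h(f)$.

A \emph{disk} is a set $D=D(a,r)=\{z\in K\mid v(z-a)\geq r\}$ with $r\in v(K^\times)$. We call $r(D)=r$ its \emph{depth}. Its closure $\overline D$ in the Berkovich line is a closed Berkovich disk. Disjoint disks $D,E$ have disjoint closures, and $v(x-y)$ has the same value $v(D-E)$ for all $x\in D$ and $y\in E$. The preimage of a disk $E$ under a nonconstant polynomial is a finite disjoint union of disks, its \emph{components}. Each component maps onto $E$, the degrees of these maps add up to the degree of the polynomial, and the preimage of $\overline E$ is the union of the closures of the components. The Julia set $J$ of a polynomial is the boundary of its Berkovich filled Julia set. These facts can be found in \cite{Ben2}. We also use the theorem of \cite{FRL1} that $h(f)$ equals the topological entropy of $f|_J$.

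A polynomial $f$ of degree at least $2$ is \emph{normalized} if $f=\pi^{-1}F$ with $F\in\OO[z]$ monic and $v(\pi)>0$. Then $f^{-1}(\OO)\subset\OO$, and every point outside $\overline\OO$ tends to $\infty$ under iteration. For such $f$ we let $\DD_n$ be the set of components of $f^{-n}(\OO)$, which we call the disks of \emph{level} $n$, and we put $\alpha(n)=|\DD_n|$.

The length of a word $w$ is $|w|$, and $a^\infty$ is the constant sequence $aaa\cdots$.

\section{Results for fields with value group $\RR$}\label{realsection}

The goal of this section is Theorem \ref{real}. The first four statements hold for any value group.

\begin{Lemma}\label{horseshoe}
Let $f$ be a polynomial of degree at least $2$, let $E$ be a disk, and let $n\geq1$. If $m\geq1$ components of $f^{-n}(E)$ lie in $E$, then $h(f)\geq\frac1n\log m$.
\end{Lemma}

\begin{proof}
The closures of these components are disjoint compact sets, and the image of each under $f^n$ contains all of them. The points whose $f^n$-orbits stay in their union form a compact invariant set. The itinerary map sends this set continuously onto the full shift on $m$ symbols. Hence $nh(f)=h(f^n)\geq\log m$.
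\end{proof}

\begin{Proposition}\label{count}
If $f$ is normalized, then $\alpha(n)\leq \exp(nh(f))$ for all $n$, and
$$h(f)=\lim_{n\to\infty}\frac{\log\alpha(n)}{n}.$$
\end{Proposition}

\begin{proof}
The inequality is Lemma \ref{horseshoe} with $E=\OO$.

The filled Julia set is $\bigcap_n\bigcup_{D\in\DD_n}\overline D$. Thus the sets $J\cap\overline D$ with $D\in\DD_n$ form a partition $\mathcal P_n$ of $J$ into open and closed sets. A decreasing sequence of closed Berkovich disks intersects in a point or in a closed Berkovich disk, and the latter has only one boundary point. So the partitions $\mathcal P_n$ separate the points of $J$. By compactness, every open cover of $J$ is refined by some $\mathcal P_k$. Since $\mathcal P_{k+n}$ refines $f^{-j}\mathcal P_k$ for $0\leq j\leq n$, the entropy of the cover is at most $\liminf_n\frac1n\log\alpha(k+n)$. Therefore $h(f)\leq\liminf_n\frac1n\log\alpha(n)$.
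\end{proof}

\begin{Lemma}\label{gap}
If $f$ is a polynomial of degree $d\geq2$, then $h(f)=0$ or $h(f)\geq\log2$.
\end{Lemma}

\begin{proof}
After an affine conjugation, $f$ is monic and $f(0)=0$. If all roots of $f$ lie in $\OO$, then the filled Julia set is $\overline\OO$, so $J$ is a point and $h(f)=0$.

Otherwise let $r<0$ be the least valuation of a root, and let $E=D(0,r)$. Outside $E$ we have $v(f(z))=dv(z)<r$, and some $z\in E$ has $v(f(z))=dr<r$. Hence $f^{-1}(E)$ is a proper subset of $E$. It contains $0$ and a root of valuation $r$, so it has at least two components. Now apply Lemma \ref{horseshoe}.
\end{proof}

\begin{Lemma}\label{wild}
Let $Q>1$ be a power of $p$, and let $A(z)=z^Q-bz$, where $\beta=v(b)$ satisfies $0<\beta<v(p)$. Put $\kappa=\beta/(Q-1)$. Let $E\subset\OO$ be a disk of depth $r$.
\begin{enumerate}[1.]
\item If $r\leq Q\kappa$, then $A^{-1}(E)$ is one disk, of depth $r/Q$.
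\item If $r>Q\kappa$, then $A^{-1}(E)$ has $Q$ components, of depth $r-\beta$. Any two of them satisfy $v(D-D')=\kappa$.
\item If $z,a\in\OO$ and $v(A(z)-A(a))<Q\kappa$, then $v(z-a)=v(A(z)-A(a))/Q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $A^{-1}(\OO)=\OO$. For $a\in\OO$, the monic polynomial $A(a+u)-A(a)$ has linear coefficient of valuation $\beta$, and its coefficients in degrees $2,\dots,Q-1$ have valuation at least $v(p)$. By the Newton polygon, its $Q-1$ nonzero roots have valuation $\kappa$. So the fiber of $A$ through $a$ consists of $Q$ points $a_1,\dots,a_Q$ with $v(a_i-a_j)=\kappa$ for $i\neq j$.

Let $m=\max_jv(z-a_j)$. If $m\leq\kappa$, then all $v(z-a_j)$ equal $m$, and $v(A(z)-A(a))=Qm$. If $m>\kappa$, then $v(A(z)-A(a))=m+\beta$. The three claims follow.
\end{proof}

For the rest of this section suppose that $v(K^\times)=\RR$. Fix a power $Q>1$ of $p$, and put $q=Q^2$ and $R=Qq/(q-1)$. Note that $R/q\leq 2/3$. Choose $\varpi\in K$ with $0<qv(\varpi)<v(p)$, and scale $v$ so that $v(\varpi)=1$.

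For $\tau\in[1,R]$, let $\beta=(Q-1)\tau/(qQ)$, which lies in $(0,1)$. Choose $b$ with $v(b)=\beta$, let $A(z)=z^Q-bz$, and define the normalized polynomial
\begin{equation}\label{firstfamily}
f_\tau=g^q,\qquad\text{where}\quad g(z)=(1-z)A(z/\varpi).
\end{equation}
Define also
$$T_0(r)=1+\max\Big\{\frac r{qQ},\ \frac rq-\beta\Big\},\qquad T_1(r)=Q+\frac rq .$$
These functions are strictly increasing and $\frac1q$-Lipschitz. They map $[0,R]$ into the disjoint intervals $[1,\frac53]$ and $[Q,R]$ respectively.

\begin{Lemma}\label{pullback}
Let $E\subset\OO$ be a disk of depth $r\leq R$. Then $f_\tau^{-1}(E)\subset D(0,1)\cup D(1,Q)$. There is one component in $D(1,Q)$, of depth $T_1(r)$. The components in $D(0,1)$ have depth $T_0(r)$, and their number is $1$ if $r\leq\tau$ and $Q$ if $r>\tau$.
\end{Lemma}

\begin{proof}
Since $v(p)>r$ and $z\mapsto z^q$ is additive on $\OO/p\OO$, the preimage of $E$ under $z\mapsto z^q$ is a single disk $E'$, of depth $r/q<1$. Modulo $\varpi\OO[u]$ we have
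$$g(\varpi u)\equiv A(u),\qquad g(1-\varpi^Qu)\equiv u.$$
So $g$ maps $D(0,1)$ and $D(1,Q)$ onto $\OO$ with degrees $Q$ and $1$, and this exhausts its degree. As $r(E')<1$, the two congruences determine $g^{-1}(E')$. The result follows from Lemma \ref{wild}, in which $Q\kappa=\tau/q$.
\end{proof}

Let $\theta=\theta_1\theta_2\cdots$ be a sequence of digits $0$ and $1$. For a binary word $w=w_1\cdots w_n$, write $w\succ\theta$ if $w$ is lexicographically strictly greater than $\theta_1\cdots\theta_n$. This is false for the empty word. Put
$$e(w)=\big|\{j\mid w_j=0\text{ and }w_{j+1}\cdots w_n\succ\theta\}\big|.$$

\begin{Proposition}\label{realize}
For every $\theta$ there is a $\tau\in[1,R]$ such that the counting function of $f_\tau$ is
$$\alpha(n)=\sum_{|w|=n}Q^{e(w)}.$$
\end{Proposition}

\begin{proof}
Put $r_\tau(w)=T_{w_1}\circ\dots\circ T_{w_n}(0)$ and $r_\tau(\theta)=\lim_nr_\tau(\theta_1\cdots\theta_n)$. The limit is uniform in $\tau$, so $\tau\mapsto r_\tau(\theta)$ is a continuous map of $[1,R]$ to itself. Let $\tau$ be a fixed point.

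We claim that $r_\tau(w)>\tau$ if and only if $w\succ\theta$. Suppose that $w$ is not a prefix of $\theta$. The maps $T_0,T_1$ are strictly increasing, and the range of $T_0$ lies below that of $T_1$, so the first digit where $w$ and $\theta$ differ decides the comparison of $r_\tau(w)$ with $r_\tau(\theta)=\tau$. If $w=\theta_1\cdots\theta_n$, then $r_\tau(w)<\tau$ because $r_\tau(\theta_{n+1}\theta_{n+2}\cdots)>0$. This proves the claim.

Give $D\in\DD_n$ the address $w$, where $w_j=0$ if $f_\tau^{j-1}(D)\subset D(0,1)$, and $w_j=1$ otherwise. By Lemma \ref{pullback}, the claim, and induction on $n$, there are $Q^{e(w)}$ disks with address $w$, and each has depth $r_\tau(w)$.
\end{proof}

It remains to choose the digits.

\begin{Definition}\label{digits}
Let $2\leq\lambda<Q+1$, and let $\mu=(\lambda-2)/(Q-1)\in[0,1)$. Define increasing concave functions on $[0,1]$ by
$$S_1(y)=\frac y\lambda,\qquad S_0(y)=\frac{1+y+(Q-1)\min\{y,\mu\}}{\lambda}.$$
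They map $[0,1)$ onto $[0,\frac1\lambda)$ and $[\frac1\lambda,1)$ respectively. Put $S_w=S_{w_1}\circ\dots\circ S_{w_n}$ and $I_w=S_w([0,1))$. The intervals $I_w$ with $|w|=n$ partition $[0,1)$, with lexicographically greater words further to the left. The sequence \emph{associated to $\lambda$} is the unique $\theta$ such that $\mu\in I_{\theta_1\cdots\theta_n}$ for all $n$.
\end{Definition}

\begin{Lemma}\label{growth}
Let $\theta$ be associated to $\lambda$, and let $\alpha(n)=\sum_{|w|=n}Q^{e(w)}$. Then $\alpha(n)\leq\lambda^n$ for all $n$, and $\sum_n\alpha(n)\lambda^{-n}=\infty$.
\end{Lemma}

\begin{proof}
By the ordering of the intervals, $w\succ\theta$ if and only if $S_w(1)\leq\mu$. The left derivative of $S_0$ at $y\in(0,1]$ is $Q/\lambda$ if $y\leq\mu$, and $1/\lambda$ otherwise. By the chain rule, for $|w|=n$ the left derivative of $S_w$ at $1$ is $Q^{e(w)}\lambda^{-n}$. Since $S_w$ is concave, this number is at most the length $|I_w|$. Summing over $w$ gives $\alpha(n)\leq\lambda^n$.

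The same formula for the word $w1$ shows that the left derivative of $S_w$ at $1/\lambda$ is $Q^{e(w1)}\lambda^{-n}$. By concavity again,
$$|I_{w0}|=S_w(1)-S_w(1/\lambda)\leq Q^{e(w1)}\lambda^{-n}.$$
Hence $\sum_{|w|=n}|I_{w0}|\leq\alpha(n+1)\lambda^{-n}$. The intervals $I_{w0},I_{w10},I_{w110},\dots$ cover all of $I_w$ except its left endpoint. Applying this to all $w$ of length $n_0$ gives
$$\sum_{n\geq n_0}\alpha(n+1)\lambda^{-n}\geq1$$
for every $n_0$. So the series diverges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
By Lemma \ref{gap}, no entropy lies in $(0,\log2)$, and $h(z^2)=0$. Given $\lambda\geq2$, take a power $Q$ of $p$ with $Q+1>\lambda$. Let $\theta$ be associated to $\lambda$, and let $\tau$ be given by Proposition \ref{realize}. Proposition \ref{count} and Lemma \ref{growth} show that the polynomial (\ref{firstfamily}) has entropy $\log\lambda$.
\end{proof}

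\section{Main Results}\label{mainsection}

We now drop the hypothesis on the value group, and prove Theorem \ref{main}.

The field $K$ contains a closed subfield $K_0$ isomorphic to $\mathbb{Q}_p$ or to $\mathbb{F}_p((T))$. The constants $\varpi,\xi,\pi,a_i$ below are chosen algebraic over $K_0$. Choose $\varpi$ with $0<2v(\varpi)<v(p)$, and scale $v$ so that $v(\varpi)=1$. Choose $\xi\in\OO$ with residue different from $0$ and $1$. Let $\ell=2$ if $p$ is odd, and $\ell=3$ if $p=2$. Put
\begin{align*}
A(z)&=z^p-\varpi^2z,\\
H(z)&=(z-1)(z-1-\varpi^2)\cdot(z-\xi)(z-\xi-\varpi)(z-\xi-\xi\varpi).
\end{align*}
Lemma \ref{wild} applies to $A$ with $\beta=2$ and $\kappa=2/(p-1)$, and $2<p\kappa\leq4$. The roots of $H$ form a \emph{pair}, whose difference has valuation $2$, and a \emph{triple}, whose differences have valuation $1$. Thus $v(H'(\zeta))=2$ at all five roots $\zeta$.

Let $N$ be an integer and $\gamma$ a rational number such that
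\begin{equation}\label{range}
3<\gamma<\ell N-4.
\end{equation}
Then $N\geq2$, and $\eta=(\gamma+4-\ell)/(\ell(N-1))$ lies in $(0,1)$. Choose $\pi$ with $v(\pi)=\gamma+4$, and $a_1,\dots,a_N$ with $v(a_i)=v(a_i-a_j)=\eta$ for $i\neq j$. Let
$$g_0(z)=\pi^{-1}H(z)\prod_{i=1}^N(z-a_i)^\ell,$$
and let $P_i$ be the principal part of $1/g_0$ at $a_i$. For $c=(c_1,\dots,c_N)\in\OO^N$ define the polynomials
\begin{equation}\label{secondfamily}
g_c=g_0\cdot\Big(1+\sum_{i=1}^Nc_iP_i\Big),\qquad f_c=g_c\circ A.
\end{equation}
Note that $g_c$ and $g_0$ have the same leading term. Finally, let $B_i=D(a_i,1)$, and let $L_\zeta=D(\zeta,\gamma+2)$ for each root $\zeta$ of $H$. These $N+5$ disks are disjoint.

\begin{Lemma}\label{branches}
The components of $g_c^{-1}(\OO)$ are the $L_\zeta$ and the $B_i$, and $g_c$ has degree one on each $L_\zeta$. Let $E\subset\OO$ be a disk of depth $r$, and let $\delta=\min\{r,v(x-c_i)\}$ for $x\in E$. Then the components of $g_c^{-1}(E)$ in $B_i$ have depth
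$$1+r-(1-1/\ell)\delta.$$
Their number is $1$ if $c_i\in E$, and $\ell$ otherwise.
\end{Lemma}

\begin{proof}
On $L_\zeta$ we have $v(g_0(z))=v(z-\zeta)-(\gamma+2)$. In the coordinate $u=(z-a_i)/\varpi$ we have $g_0=u^\ell G_0(u)$, where $G_0\in\OO[u]$ reduces to a nonzero constant by the choice of $\eta$. So $1/G_0=\sum_k\epsilon_ku^k$ on $\OO$, where $\epsilon_0$ is a unit, $\epsilon_k\in\mm$ for $k\geq1$, and $\epsilon_k\to0$. Since $P_i=\sum_{k<\ell}\epsilon_ku^{k-\ell}$, the function $P_i$ takes values in $\mm$ outside $B_i$, and $1/g_0-P_i$ takes values in $\mm$ on $B_i$.

It follows that $v(g_c)=v(g_0)$ outside $\bigcup_iB_i$. In particular $g_c$ maps $L_\zeta$ onto $\OO$ with degree one. On $B_i$ we have
$$g_c-c_i=g_0\cdot\Big(1-c_i\big(1/g_0-P_i\big)+\sum_{j\neq i}c_jP_j\Big),$$
so $v(g_c-c_i)=\ell v(u)$ there. Hence $g_c=c_i+u^\ell G(u)$, where $G\in\OO[u]$ reduces to a nonzero constant. Thus $g_c$ maps $B_i$ onto $\OO$ with degree $\ell$, and we have accounted for the whole degree of $g_c$.

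As $p\nmid\ell$, the polynomial $G$ has an $\ell$th root which converges on $\OO$ and reduces to a nonzero constant. Then $u\mapsto uG(u)^{1/\ell}$ is an isometric bijection of $\OO$, so it is enough to consider the map $u\mapsto c_i+u^\ell$. Under this map the preimage of $E$ is one disk of depth $r/\ell$ if $c_i\in E$, and consists of $\ell$ disks of depth $\delta/\ell+r-\delta$ otherwise. Returning to the coordinate $z$ adds $1$ to the depth.
\end{proof}

In particular the roots of $g_c$ lie in $\OO$, so $f_c$ is normalized. By Lemma \ref{wild}, each $A^{-1}(L_\zeta)$ consists of $p$ disks of depth $\gamma$. Let $\UU$ be the set of these $5p$ disks, which does not depend on $c$. Each $U\in\UU$ is mapped bijectively onto $\OO$ by $f_c$, with
\begin{equation}\label{similar}
v(f_c(x)-f_c(y))=v(x-y)-\gamma\qquad\text{for }x,y\in U.
\end{equation}
Suppose that $U\neq U'$ lie over $L_\zeta$ and $L_{\zeta'}$. Lemma \ref{wild} gives
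\begin{equation}\label{distances}
v(U-U')=\begin{cases}\kappa&\text{if }\zeta=\zeta',\\ v(\zeta-\zeta')/p&\text{if }\zeta\neq\zeta'.\end{cases}
\end{equation}
The rest of $f_c^{-1}(\OO)$ is $W=A^{-1}(\bigcup_iB_i)$. It is contained in $\mm$, whereas the disks in $\UU$ consist of units.

Fix $U^0\in\UU$ over a root of the triple, and $U^1\in\UU$ over a root of the pair. Let $k=k_1k_2\cdots$ be a sequence of digits in $\{0,1,\dots,N\}$. For $1\leq i\leq N$ and $j\geq1$, put $\omega_{ij}=U^1$ if $i\leq k_j$, and $\omega_{ij}=U^0$ otherwise.

\begin{Lemma}\label{itinerary}
For every $k$ there is a $c\in\OO^N$ such that $f_c^{j-1}(c_i)\in\omega_{ij}$ for all $i$ and $j$, and such that the coefficients of $f_c$ lie in a finite extension of $K_0$.
\end{Lemma}

\begin{proof}
By (\ref{similar}) and completeness, for each $c$ and $i$ there is a unique point $x_i(c)$ with $f_c^{j-1}(x_i(c))\in\omega_{ij}$ for all $j$. Let $c,c'\in\OO^N$ and $m=\min_iv(c_i-c_i')$. By (\ref{secondfamily}) we have $v(f_c-f_{c'})\geq m$ on every $U\in\UU$. So for $x,y\in U$,
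$$v(x-y)\geq\gamma+\min\{m,\ v(f_c(x)-f_{c'}(y))\}.$$
Applying this along the orbits of $x_i(c)$ and $x_i(c')$ gives $v(x_i(c)-x_i(c'))\geq\min\{\gamma+m,n\gamma\}$ for all $n$. Thus $c\mapsto(x_i(c))_i$ is a contraction of $\OO^N$, and we take its fixed point.

Let $K_1$ be the finite extension of $K_0$ generated by $\varpi,\xi,\pi$, the $a_i$, and the roots of $H\circ A$. If $c\in K_1^N$, then the inverse branches $\OO\to U$ preserve $K_1\cap\OO$ by Hensel's lemma, so $x_i(c)\in K_1$. Since $K_1$ is complete, the fixed point lies in $K_1^N$.
\end{proof}

From now on $c$ is given by Lemma \ref{itinerary}, and $f=f_c$. Let $w=w_1\cdots w_n$ be a word in the alphabet $\UU$, possibly empty. If $w$ is a prefix of $\omega_{i1}\omega_{i2}\cdots$, put $\delta_i(w)=\gamma n$. Otherwise put
$$\delta_i(w)=\gamma j+v(w_{j+1}-\omega_{i,j+1}),$$
where $j+1$ is the first position at which the two differ. For $t>0$ and $s\geq1$ define
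\begin{align*}
\chi(i,w)&=\gamma|w|-1-(1-1/\ell)\delta_i(w),\\
\Phi(t,s)&=p\ell\sum_{i=1}^N\sum_wt^{|w|+1}s^{\chi(i,w)}\in(0,\infty].
\end{align*}

Call $E\in\DD_m$ a \emph{return disk} if $m=0$ or $E\subset W$. For a return disk $E\in\DD_m$, let $E_w\in\DD_{m+|w|}$ be the component of $f^{-|w|}(E)$ such that $f^{j-1}(E_w)\subset w_j$ for $1\leq j\leq|w|$. Every disk of every level is of the form $E_w$ in exactly one way. The components of $f^{-1}(E_w)$ in $A^{-1}(B_i)$ will be called the $(i,w)$-\emph{successors} of $E$. They are return disks of level $m+|w|+1$. Every return disk is reached from $\OO$ by a unique chain of successors.

\begin{Lemma}\label{successors}
Let $E$ be a return disk.
\begin{enumerate}[1.]
\item If $1\leq s\leq\sqrt2$, then the sum of $s^{r(D)}$ over the $(i,w)$-successors $D$ of $E$ is at most $p\ell\,s^{r(E)+\chi(i,w)}$.
\item Suppose that $c_i\notin E_w$, which always holds if $E\subset W$. If $r(E)+\chi(i,w)>2$, then $E$ has exactly $p\ell$ such successors, each of depth $r(E)+\chi(i,w)$.
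\end{enumerate}
\end{Lemma}

\begin{proof}
By (\ref{similar}), $r(E_w)=r(E)+\gamma|w|$. We claim that
$$\min\{r(E_w),v(x-c_i)\}=\delta_i(w)\qquad\text{for }x\in E_w.$$
If $w$ is not a prefix of $\omega_{i1}\omega_{i2}\cdots$, this follows by applying (\ref{similar}) until the orbits of $x$ and $c_i$ enter different disks of $\UU$. If $w$ is a prefix, of length $n$, then $v(x-c_i)=\gamma n+v(f^n(x)-f^n(c_i))$. When $E\subset W$ the last term is $0$, because $f^n(x)\in\mm$ and $f^n(c_i)$ is a unit. When $E=\OO$ we have $r(E_w)=\gamma n$. This proves the claim. The orbit of $c_i$ avoids $W$, so $c_i\notin E_w$ if $E\subset W$.

By Lemma \ref{branches}, $g_c^{-1}(E_w)$ has at most $\ell$ components in $B_i$, and exactly $\ell$ if $c_i\notin E_w$. Their depth is $r'=r(E)+\chi(i,w)+2$, and $r'\geq1$. By Lemma \ref{wild}, the preimage of each under $A$ is either $p$ disks of depth $r'-2$, or one disk of depth $r'/p$. The first claim follows, since $s^{r'/p}\leq s^{r'}\leq ps^{r'-2}$. In the second claim $r'>4\geq p\kappa$, so the first alternative holds.
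\end{proof}

For the lower bound on the entropy we use the theorem of Cram\'er and Chernoff \cite{Chernoff} in the following form. If $Z_1,Z_2,\dots$ are independent copies of a real random variable $Z$ with finitely many values, then
$$\lim_{m\to\infty}\mathbb{P}(Z_1+\dots+Z_m\geq0)^{1/m}=\inf_{s\geq1}\mathbb{E}(s^Z).$$

\begin{Proposition}\label{criterion}
Let $0<t<\frac1{5p}$. Suppose that $\Phi(t,s)\geq1$ for all $s\geq1$, with equality for some $s\leq\sqrt2$. Then $h(f)=-\log t$.
\end{Proposition}

\begin{proof}
First let $0<t'<t$, and choose $s\in[1,\sqrt2]$ with $\Phi(t,s)=1$. Then $\Phi(t',s)<1$. By the first part of Lemma \ref{successors}, the sum of $(t')^ns^{r(E)}$ over all $n$ and all return disks $E\in\DD_n$ is at most $\sum_m\Phi(t',s)^m$. Since $s^{r(E)}\geq1$, and every disk of every level is some $E_w$,
$$\sum_n\alpha(n)(t')^n\leq\frac1{(1-5pt')(1-\Phi(t',s))}<\infty.$$
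By Proposition \ref{count}, $h(f)\leq-\log t'$.

Now let $t'>t$, so that $\Phi(t',s)>1$ for all $s\geq1$. Choose $U\in\UU$ with $v(U-\omega_{11})=0$. Then $\chi(1,U)=\gamma-1>2$. By the second part of Lemma \ref{successors}, $\OO$ has a successor $E_*\in\DD_2$ of depth greater than $2$.

For a finite set $\Sigma$ of pairs $(i,w)$ containing $(1,U)$, let $\Phi_\Sigma(s)$ be the corresponding partial sum of $\Phi(t',s)$. It tends to infinity with $s$. The sets $\{s\geq1\mid\Phi_\Sigma(s)\leq1\}$ are compact, decrease as $\Sigma$ grows, and have empty intersection. So we can fix $\Sigma$ with
$$\vartheta=\min_{s\geq1}\Phi_\Sigma(s)>1.$$

Give $(i,w)\in\Sigma$ the weight $p\ell(t')^{|w|+1}$, and give a sequence of pairs the product of the weights of its terms. Apply the Cram\'er--Chernoff theorem to $\chi$, with probabilities proportional to the weights. It shows that the sequences in $\Sigma^m$ on which $\chi$ has nonnegative sum have total weight $\vartheta^{m+o(m)}$. Each such sequence has a cyclic rotation whose partial sums are all nonnegative: begin just after a place where the partial sum is least. Hence the sequences with all partial sums nonnegative have total weight at least $\vartheta^{m+o(m)}/m$.

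Starting at $E_*$, take successors along one of these sequences. The depth never falls below $r(E_*)>2$, so Lemma \ref{successors} produces $(p\ell)^m$ disks. Different sequences produce different disks, because chains of successors are unique. If $\Lambda$ is the largest value of $|w|+1$ on $\Sigma$, we obtain
$$\sum_{n\leq2+m\Lambda}\alpha(n)(t')^n\geq(t')^2\,\vartheta^{m+o(m)}/m.$$
Thus $\alpha(n)(t')^n>1$ for some $n$, and $h(f)>-\log t'$ by Proposition \ref{count}. Letting $t'$ tend to $t$ from both sides finishes the proof.
\end{proof}

The next lemma shows that the digits enter $\Phi$ as the coefficients of an expansion in powers of one number $\rho$.

\begin{Lemma}\label{formula}
Put $X=ts^\gamma$, $Y=s^{-(1-1/\ell)}$, $\rho=XY^\gamma=ts^{\gamma/\ell}$, and
$$M=(p-1)Y^\kappa+2pY^{1/p}+2p.$$
If $5pX\geq1$, then $\Phi(t,s)=\infty$. If $5pX<1$, then
\begin{equation}\label{expansion}
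\Phi(t,s)=\frac{p\ell t}{s}\sum_{j\geq0}\rho^j\Big(N+\frac{X}{1-5pX}\big(NM+p(1-Y^{1/p})^2k_{j+1}\big)\Big)
\end{equation}
and
\begin{equation}\label{bounds}
\frac{p\ell Nt}s\leq\Phi(t,s)\leq\frac{p\ell Nt}{s(1-5pX)}.
\end{equation}
\end{Lemma}

\begin{proof}
By definition, $\Phi(t,s)=\frac{p\ell t}s\sum_i\sum_wX^{|w|}Y^{\delta_i(w)}$. The empty word gives the lower bound in (\ref{bounds}), and $Y\leq1$ gives the upper bound.

Fix $i$. The prefix of $\omega_{i1}\omega_{i2}\cdots$ of length $j$ contributes $\rho^j$ to the inner sum. The words which first differ from this sequence at position $j+1$ contribute
$$\rho^jX\sum_{U\neq\omega_{i,j+1}}Y^{v(U-\omega_{i,j+1})}\sum_{n\geq0}(5pX)^n .$$
By (\ref{distances}), the sum over $U$ equals $M$ if $\omega_{i,j+1}=U^0$. If $\omega_{i,j+1}=U^1$, it equals
$$(p-1)Y^\kappa+pY^{2/p}+3p=M+p(1-Y^{1/p})^2.$$
The second case occurs for exactly $k_{j+1}$ values of $i$.
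\end{proof}

The definition of $\Phi$ and Lemma \ref{formula} involve only the numbers (\ref{distances}), so they make sense for every real $\gamma>0$.

\begin{Lemma}\label{choice}
There is a constant $\lambda_p>5p$, depending only on $p$, with the following property. For every real $\lambda\geq\lambda_p$ there are an integer $N$ and a rational number $\gamma$ satisfying (\ref{range}), and a sequence of digits $k$, such that $\min_{s\geq1}\Phi(1/\lambda,s)=1$ and the minimum is attained at some $s<\sqrt2$.
\end{Lemma}

\begin{proof}
Let $\lambda$ be large and $t=1/\lambda$. Choose $N$ with $1.1\leq p\ell Nt\leq1.2$. Define $\gamma_-<\gamma_+$ by
$$5p\,(1.4)^{\gamma_-}=5p\,(1.05)^{\gamma_+}=\lambda.$$
Both numbers have the order of $\log\lambda$, and $N$ has the order of $\lambda$. So for $\lambda$ beyond a bound depending only on $p$,
\begin{equation}\label{large}
3<\gamma_-<\gamma_+<\ell N-4,\qquad(13/14)^{\gamma_-}<1/13,\qquad(1.05)^{\gamma_-/\ell}\geq p\ell.
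\end{equation}
For $\gamma\in[\gamma_-,\gamma_+]$ and any $k$, Lemma \ref{formula} and (\ref{large}) give the following.
\begin{enumerate}[(a)]
\item If $s\geq1.4$, then $\Phi(t,s)=\infty$.
\item If $s\leq1.05$, then $\Phi(t,s)\geq1.1/1.05>1$.
\item If $s\geq1.05$ and $5pX<1$, then $\Phi(t,s)$ is strictly increasing in each digit, and $N\rho\geq1$.
\end{enumerate}
Give the set of digit sequences the product topology. Where $5pX<1$ we have $\rho\leq X<\frac1{5p}$, and (\ref{expansion}) tends to infinity as $5pX\to1$, uniformly in $k$. So $\Phi$ is a continuous function of $(\gamma,k,s)$ with values in $(0,\infty]$, and it is finite at $s=1$. By (a), the minimum
$$\Psi(\gamma,k)=\min_{s\geq1}\Phi(t,s)$$
exists, is attained at some $s<1.4<\sqrt2$, and is continuous in $(\gamma,k)$.

We first choose $\gamma$. If $\gamma=\gamma_+$, then $\Phi(t,s)=\infty$ for $s\geq1.05$, so $\Psi>1$ by (b). If $\gamma=\gamma_-$ and $s=1.3$, then $5pX=(13/14)^{\gamma_-}<1/13$, so $\Psi<1$ by (\ref{bounds}). Hence $\Psi(\gamma,1^\infty)=1$ for some $\gamma\in(\gamma_-,\gamma_+)$. By (b) and (c),
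$$\Psi(\gamma,0^\infty)<1<\Psi(\gamma,N^\infty).$$
These strict inequalities persist under a small change of $\gamma$. We fix a rational $\gamma\in(\gamma_-,\gamma_+)$ satisfying them.

We now choose digits one at a time so that
\begin{equation}\label{bracket}
\Psi(\gamma,k_1\cdots k_n0^\infty)\leq1\leq\Psi(\gamma,k_1\cdots k_nN^\infty).
\end{equation}
This holds for $n=0$. Given $k_1,\dots,k_n$, let $k_{n+1}$ be the largest digit $a$ such that $\Psi(\gamma,k_1\cdots k_na0^\infty)\leq1$. If $a=N$, then (\ref{bracket}) holds for $n+1$. If $a<N$, then $\Phi(t,s)>1$ for all $s$ when the digits are $k_1\cdots k_n(a+1)0^\infty$. Replacing these digits by $k_1\cdots k_naN^\infty$ changes $\sum_j\rho^jk_{j+1}$ by
$$\rho^n\Big(\frac{N\rho}{1-\rho}-1\Big),$$
which is nonnegative in the range (c). For all other $s$ we have $\Phi(t,s)>1$ whatever the digits are. So (\ref{bracket}) again holds for $n+1$.

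Both sequences in (\ref{bracket}) converge to $k=k_1k_2\cdots$. By continuity, $\Psi(\gamma,k)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda\geq\lambda_p$, and take $N$, $\gamma$ and $k$ from Lemma \ref{choice}. Lemma \ref{itinerary} provides $c$ such that the polynomial $f_c$ of (\ref{secondfamily}) has the itineraries prescribed by $k$ and has coefficients in a finite extension of $K_0$. By Proposition \ref{criterion} with $t=1/\lambda$, we have $h(f_c)=\log\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{transcendental}]
Apply Theorem \ref{main} to a transcendental number $\lambda\geq\lambda_p$.
\end{proof}

\end{document}
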